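\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dx}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{KPZ Scaling Limit for Last Passage Percolation\\ with an Open Set of Weight Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
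\maketitle
\sloppy

\begin{abstract}
Directed last passage percolation on $\Z^2$ with i.i.d.\ weights describes the totally asymmetric simple exclusion process (TASEP) with a general waiting time distribution. We prove that it lies in the KPZ universality class for every weight distribution which obeys an exponential moment bound and is close enough to the exponential distribution. The distribution stays fixed as the size $n$ grows, and it may be bounded or discrete. In a prescribed compact range of directions the limit shape is $C^2$ with non-zero curvature, the passage times have GUE Tracy-Widom fluctuations of order $n^{1/3}$, and they converge jointly to the directed landscape. In the stationary state, which is not explicit, the limit law is the Baik-Rains distribution $F_w$, and the variance has the same scaling function as for the stationary TASEP. The proof shows that the directed landscape is a stable fixed point of renormalization, up to four parameters.
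\end{abstract}

\section{Scaling limit and main result}\label{sect1}

Let $\omega(i,j)$, $(i,j)\in\Z^2$, be independent random variables with law $\mu$. The weight of an up/right path is the sum of $\omega$ over its sites, the first one excluded. The last passage time between two sites is the largest weight of a path joining them. For $\omega\geq0$ these times encode a TASEP whose particles wait for a time with law $\mu$ before they jump to a vacant site, or equivalently a series of queues with service law $\mu$.

If $\mu$ is exponential, the large scale behavior is known in detail. Johansson \cite{Jo} found fluctuations of order $n^{1/3}$ with the Tracy-Widom distribution $F_{\rm GUE}$. For the stationary process Ferrari and Spohn \cite{FS} obtained the Baik-Rains distributions $F_w$ \cite{BR}. Their second moments
\begin{equation}
g_{\rm sc}(w)=\int s^2\,\dx F_w(s)
\end{equation}
govern the space-time covariance \cite{FS,BFP}. The full scaling limits are the KPZ fixed point \cite{MQR} and the directed landscape $\cL(x,s;y,t)$ \cite{DOV,DV}. A main motivation for this work, stressed in \cite{FS}, is universality: the limits should not depend on the microscopic rules, in particular not on $\mu$. The proofs, however, rest on algebraic identities which hold for exponential and geometric weights and are lost under an arbitrarily small generic change of $\mu$. We show that the limits survive such a change.

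We denote the site $(t+x,t-x)$ by $\langle x,t\rangle$ and call $x$ space and $t$ time. Fix a direction $\nu\in(-1,1)$. For integers $s<t$ and real $x,y$ let
\[
G_{s,t}(x,y)=\text{last passage time from }\langle\lfloor x+\nu s\rfloor,s\rangle\text{ to }\langle\lfloor y+\nu t\rfloor,t\rangle,
\]
equal to $-\infty$ if there is no path. The limit shape is $\gamma(\nu)=\lim_n n^{-1}\E G_{0,n}(0,0)$. For functions $f,g$ and kernels $K,K'$ we use max-plus products,
\begin{gather*}
fK(y)=\sup_x[f(x)+K(x,y)],\qquad fKg=\sup_y[fK(y)+g(y)],\\
KK'(x,y)=\sup_z[K(x,z)+K'(z,y)].
\end{gather*}
Thus $G_{s,u}=G_{s,t}G_{t,u}$. A function is \emph{supported} in a set if it equals $-\infty$ outside, is bounded above, and is somewhere finite. We write $f_I$ for the function equal to $f$ on $I$ and to $-\infty$ elsewhere. For $\theta=(v,p,\sigma,\tau)\in\R^2\times(0,\infty)^2$ we set
\begin{equation}
L^\theta_{s,t}(x,y)=v(t-s)+p(y-x)+\sigma\cL(x,\tau s;y,\tau t),\qquad \beta=\sigma/\tau.
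\end{equation}
Finally, $\cW(X,Y)=\sup|\E\phi(X)-\E\phi(Y)|$, the supremum over all 1-Lipschitz $\phi$, is the Wasserstein distance between the laws of $X$ and $Y$.

\begin{theorem}\label{MainThm}
Let $0<\nu_0<1$ and $0<a<1/2$. There are $\e_0,\kappa,C>0$ with the following property. Assume
\begin{equation}\label{Assum}
\int e^{a|x|}\mu(\dx x)\leq2,\qquad \cW(\mu,{\rm Exp}(1))\leq\e_0.
\end{equation}
Then for every $|\nu|\leq\nu_0$ there is a $\theta=\theta(\mu,\nu)$, with $C^{-1}\leq\sigma,\tau\leq C$, such that
\begin{equation}\label{MainEq}
n^{-1/3}\,\cW\big(fG_{0,n}g,\ fL^\theta_{0,n}g\big)\leq Cn^{-1/8}
\end{equation}
for all $n\geq C$ and all $f,g$ supported in $[-n^{2/3+\kappa},n^{2/3+\kappa}]$.
\end{theorem}

Here $f$ is an arbitrary initial condition, and the choice of $g$ gives access to all multi-point distributions at time $n$. The theorem covers Gamma distributions with shape near one, exponential variables truncated at a high level or rounded to a fine grid, and $(1-q){\rm Exp}(1)+q\mu'$ for any $\mu'$ with an exponential moment and $q$ small.

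Let $\bar G_{s,t}(x,y)=G_{s,t}(x,y)-v(t-s)-p(y-x)$.

\begin{corollary}\label{Cor}
Assume (\ref{Assum}). Then $\gamma$ is $C^2$ on $[-\nu_0,\nu_0]$, with $\gamma=v$, $\gamma'=p$, and $\gamma''=-2\beta<0$. For $|\nu|\leq\nu_0$,
\[
\frac{\bar G_{\lfloor sn\rfloor,\lfloor tn\rfloor}\big(x(\tau n)^{2/3},y(\tau n)^{2/3}\big)}{\sigma(\tau n)^{1/3}}\ \longrightarrow\ \cL(x,s;y,t)
\]
in the sense of finite-dimensional distributions. In particular
\[
\lim_{n\to\infty}\Pb\big(G_{0,n}(0,0)\leq\gamma(\nu)n+s\,\sigma(\tau n)^{1/3}\big)=F_{\rm GUE}(s).
\]
\end{corollary}

For general $\mu$ the stationary state is not explicit. It is reached by starting the growth in the remote past and recording height differences, that is, through Busemann functions \cite{GRS}. Accordingly we set
\[
Y_{n,T}(w)=\frac{\bar G_{-T,n}\big(0,w(\tau n)^{2/3}\big)-\bar G_{-T,0}(0,0)}{\sigma(\tau n)^{1/3}}
\]
and let $T\to\infty$ first. The next result extends the last passage form of the theorems of \cite{FS,BFP} to non-exponential weights.

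\begin{theorem}\label{StatThm}
Assume (\ref{Assum}) and $|\nu|\leq\nu_0$. For all $w,s\in\R$,
\[
\lim_{n\to\infty}\limsup_{T\to\infty}\Big(\big|\Pb(Y_{n,T}(w)\leq s)-F_w(s)\big|+\big|\Var Y_{n,T}(w)-g_{\rm sc}(w)\big|\Big)=0.
\]
\end{theorem}

Our results do not settle universality for all $\mu$. The constant $\e_0$ is small and not explicit. It does not depend on $n$, though, and the parameters $\theta$ are the true renormalized ones of the model.

Earlier limit theorems for general weights concern regimes in which the model approaches a solvable one as $n\to\infty$. Examples are thin rectangles \cite{BS,BM} and polymers at vanishing inverse temperature \cite{AKQ}. Beyond last passage percolation, convergence to the landscape is known for further solvable models \cite{ACH} and for exclusion processes in a perturbative limiting regime around the TASEP \cite{QS,DZ}. For general weights, optimal tail exponents were derived in \cite{GH} under the \emph{assumption} of curvature and of $n^{1/3}$ fluctuations. We know of no published proof of the exponent $1/3$, in a fixed direction, for a fixed $\mu$ other than the exponential and geometric laws and their affine images.

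The proof is an induction over scales. Suppose that $G$ is close to $L^\theta$ on short time intervals. We cut a long interval into slabs and replace $G$ by $L^\theta$ slab by slab. To first order one has to understand a single slab of $G$ placed between two profiles $h$ and $B$ of the landscape. These profiles are locally Brownian, so the event $\{h+B\leq m\}$ is a hard wall for a planar Brownian motion, and the slab modifies the wall locally. The heat kernel with an absorbing wall is an odd function of the distance to the wall. For this reason only four moments of the modification matter at large scales. They can be cancelled by adjusting the four parameters $\theta$, and what remains contracts.

Several ingredients come from earlier work. Comparison with a solvable semigroup is the strategy of Quastel and Sarkar \cite{QS}. The Lindeberg exchange of thin slabs is due to Dauvergne and Zhang \cite{DZ}. So is the observation, used in Section~\ref{sect6}, that near a maximizer only one scalar variable matters unless geodesics branch. Our Brownian comparisons build on \cite{CH,DOV,SV,Da}. The scheme of improving an approximation while readjusting finitely many parameters is familiar from regularity theory \cite{AL}, and the propagation of tail bounds is in the spirit of \cite{GH}.

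Section~\ref{sect2} reduces Theorem~\ref{MainThm} to a finite size criterion. Sections~\ref{sect3} and~\ref{sect4} are preparatory. The first and second order terms of the exchange are estimated in Sections~\ref{sect5} and~\ref{sect6}, and the induction is closed in Section~\ref{sect7}. Section~\ref{sect8} proves Corollary~\ref{Cor} and Theorem~\ref{StatThm}. The appendices contain the Brownian comparisons and the tail bounds.

\section{Reduction to a finite size criterion}\label{sect2}

Given $\theta$ and an integer $r$, we rescale as follows. We subtract the linear function $v(t-s)+p(y-x)$ and measure time, space, and weight in units of $r$, $r^{2/3}$, and $r^{1/3}$. This turns $G_{0,r}$ and $L^\theta_{0,r}$ into kernels $\hat G_r$ and $\hat L_r$. For a path $\pi$ contributing to $\hat G_r(x,y)$, let $H(\pi)$ be its rescaled weight. Let $\osc\pi$ be its largest rescaled distance from $x$, in the frame moving with velocity $\nu$. We put
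\[
\dist_W(K,K')=\sup\{\cW(fKg,fK'g):\ f,g\text{ supported in }[-W,W]\}.
\]
We write $\|Z\|=\inf\{c:\E e^{|Z|/c}\leq2\}$ and $\psi_A(z)=\sup_{|c|\leq A}(2cz-c^2)$. The function $\psi_A$ equals $z^2$ for $|z|\leq A$ and continues linearly.

Let $\e>0$ be a small absolute constant. To a power $N$ of two we associate
\[
\delta=N^{-1/7},\qquad \Lambda=N^{\e},\qquad W=N^{30\e},\qquad \bar W=W\log N.
\]
Let $Z_r\geq0$ be the smallest number such that, for $|x|\leq1$,
\begin{align}
H(\pi)&\leq Z_r-\max\{\beta\psi_{\bar W}(y-x),\osc\pi\}&&\text{for all $y$ and all $\pi$ from $x$ to $y$},\label{Z1}\\
\hat G_r(x,y)&\geq-Z_r-\beta(y-x)^2&&\text{for }|y-x|\leq\bar W.\label{Z2}
\end{align}

\begin{definition}
Fix an integer $n_0$. Condition ${\rm C}(N,\theta)$ holds if for all integers $r\in[n_0N/2,n_0N]$
\begin{equation}\label{Cond}
\dist_W(\hat G_r,\hat L_r)\leq\delta,\qquad \|Z_r\|\leq\sqrt\Lambda.
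\end{equation}
\end{definition}

\begin{theorem}\label{Crit}
There is an $\e>0$, and for all $\sigma_0,\tau_0>0$ there is an arbitrarily large $N_0$, such that the following holds for every $\mu$, $\nu$, $n_0$, and $\theta_0=(v_0,p_0,\sigma_0,\tau_0)$. If ${\rm C}(N,\theta_0)$ holds for all powers of two $N\in[N_0^{1/3},N_0]$, then (\ref{MainEq}) holds for some $\theta$ with $\sigma/\sigma_0,\tau/\tau_0\in[1/2,2]$. One may take $\kappa=29\e$, and $C$ depending only on $n_0$ and $N_0$.
\end{theorem}

The hypothesis involves only finitely many weights, which makes it stable under a change of $\mu$.

\begin{proof}[Proof of Theorem~\ref{MainThm}]
First let $\mu={\rm Exp}(1)$, so that $\gamma(\nu)=2+2\sqrt{1-\nu^2}$, and fix a direction $\nu_*$. We use two known facts.
\begin{itemize}
\item For a suitable $\theta_0$, $\hat G_r$ converges in law to $\hat L_r$, whose law does not depend on $r$, uniformly on compact sets \cite{DV}.
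\item Take a parallelogram with duration of order $r$, width $r^{2/3}$, and direction in a compact subset of $(-1,1)$. Except with probability $Ce^{-cz}$, all passage times from its first third to its last third are within $zr^{1/3}$ of the value given by $\gamma$ \cite[Theorems 4.1 and 4.2]{BGZ}.
\end{itemize}
Let $X(\varphi)$ be the largest rescaled deviation of this kind among pairs of points in $[-C\varphi,C\varphi]\times[-1,2]$ with time difference at least one and direction in the compact set. A union bound gives $X(\varphi)\leq X_*+C\log\varphi$ for all $\varphi\geq2$, with $\|X_*\|\leq C$.

Let $\osc\pi=\varphi$ and split $\pi$ at its farthest point. Prolong the first piece by one unit of time at both ends, with velocity $c\varphi$ in the direction of its displacement. By superadditivity and concavity, the weight of the piece is at most $3X(\varphi+2)$ plus the value given by the tangent to $\gamma$ at that velocity. This value is at most $-c'\varphi^2$. The second piece is treated likewise with velocity zero. Hence $H(\pi)\leq6X(\varphi+2)-c'\varphi^2$. For $|y|\leq C\bar W$ and large $r$ we also have $|\hat G_r(x,y)+\beta(y-x)^2|\leq X(C\bar W)+1$. Together these give
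\begin{equation}\label{ExpTail}
\limsup_{r\to\infty}\|Z_r\|\leq C\log N.
\end{equation}
The same tails and the convergence in law give $\dist_W(\hat G_r,\hat L_r)\to0$ for fixed $W$.

So for $N_0$ large, and then $n_0$ large, both bounds in (\ref{Cond}) hold with an extra factor $1/2$ for all $N\in[N_0^{1/3},N_0]$. The argument is uniform over $|\nu-\nu_*|\leq(n_0N_0)^{-1}$, since such a change moves the endpoints by a bounded number of sites.

Now let $\mu$ satisfy (\ref{Assum}), and couple each weight $\omega$ to an exponential $\omega'$ with $\E|\omega-\omega'|\leq\e_0$. The kernels and $Z_r$ change by at most $r^{-1/3}\sum|\omega-\omega'|$, a sum over a fixed finite set. The variables $\exp(2Z_r/\sqrt\Lambda)$ are uniformly integrable once $r^{-1/3}\leq a/4$. Thus (\ref{Cond}) holds for small $\e_0$. Finitely many $\nu_*$ suffice to cover $[-\nu_0,\nu_0]$, and Theorem~\ref{Crit} applies.
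\end{proof}

\noindent\textbf{Conventions.} From now on $N$ is large. Exponents written as $C$ are absolute constants. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\eta>0$ one has $|X|\leq N^\eta Y$ provided $\e$ is small enough and then $N$ is large enough. For instance $W^C\prec1$.

A quantity is \emph{negligible} if it can be made smaller than any prescribed power of $1/N$. Auxiliary integers, such as $k$ below, may depend on that power and on $\e$. An event holds \emph{w.o.p.}\ (with overwhelming probability) if its complement has negligible probability. Each estimate is used polynomially many times, and all passage times $fKg-\sup f-\sup g$ that occur have polynomially bounded second moments. Negligible events therefore contribute negligible errors, which we do not display.

The parameters $\sigma,\tau$ stay in a compact set and only affect constants. In Sections~\ref{sect3}--\ref{sect6} we write the formulas for $\sigma=\tau=1$. Brownian motions have variance $2$.

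\section{Local structure of the landscape}\label{sect3}

Write $\cL_t=\cL(\cdot,0;\cdot,t)$. We use the following facts from \cite{DOV}. The landscape has independent increments and is invariant under $1:2:3$ scaling, translations, reflection, and exchange of the two endpoints. Up to logarithmic factors and a random constant with exponential tails, $\cL_t(x,y)+(x-y)^2/t$ is bounded by $t^{1/3}$, and it is H\"older continuous with exponent $1/2$ in space and $1/3$ in time \cite[Section 10]{DOV}.

A random function on an interval $J$ is \emph{nearly Brownian} if the law of its increments is at most $\Lambda$ times Wiener measure, plus a measure of negligible mass. For a pair of functions we compare with two independent Brownian motions. The following is proved in Appendix~\ref{AppA}.

\begin{proposition}\label{Struct}
Let $\Lambda\leq A\leq N$, let $J\subset[-A,A]$ be an interval of length at most $A^{-3}$, and let $f,g$ be supported in $[-A,A]$.
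\begin{itemize}
\item[(a)] $f\cL_1$ is nearly Brownian on $J$.
\item[(b)] There are an integer $k$ independent of $N$, nearly Brownian functions $\xi_1,\dots,\xi_k$ on $J$, and random functions $q_j$, such that w.o.p.
\[
\cL_1(x,y)=\max_{j\leq k}[q_j(x)+\xi_j(y)],\qquad |x|\leq A,\ y\in J.
\]
For $i<j$ there is a function $\xi_{ij}$ such that the pair $(\xi_i,\xi_{ij})$ is nearly Brownian and, with a random constant $c_{ij}$,
\begin{equation}\label{Record}
(\xi_j-\xi_i)(y)=\max\Big\{c_{ij},\ \max_{z\in J,\,z\leq y}(\xi_{ij}-\xi_i)(z)\Big\}.
\end{equation}
\item[(c)] Up to a measure of negligible mass, $f\cL_1g$ has a density whose variation is at most $A^C$.
\end{itemize}
\end{proposition}

\begin{lemma}\label{Peaks}
Let $B$ be nearly Brownian on $J$ and let $h$ be deterministic. Consider at most $N$ intervals $I_i\subset J$ at mutual distance at least $a$. W.o.p.\ at most $\Lambda$ of the finite numbers $\sup_{I_i}(h+B)$ are within $\sqrt a$ of the largest one.
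\end{lemma}

\begin{proof}
We may take $B$ Brownian. For a set $S$ of $j$ indices, let $E_S$ be the event that the corresponding suprema are within $\sqrt a$ of the largest. Let $F_S$ be the event that they exceed all the others. Add to $B$ a piecewise linear function equal to $2\sqrt a$ on the intervals in $S$ and to $0$ on the others. This maps $E_S$ into $F_S$, and the Cameron-Martin norm of the shift is bounded in terms of $j$. By H\"older's inequality $\Pb(E_S)\leq C_j\Pb(F_S)^{1-1/j}$. The $F_S$ are disjoint, so $\sum_S\Pb(E_S)\leq C_jN$. The left side is the $j$-th binomial moment of the number in question. Now apply Markov's inequality with $j$ large.
\end{proof}

For independent Brownian motions starting at zero,
\begin{align}
\Pb(B_1\leq B_2+\eta,\ B_2\leq B_3+\eta\text{ on }[0,\rho])&\leq C(\eta^2/\rho)^{3/2},\label{Wedge1}\\
\Pb(\max\{B_1,B_2\}\leq B_3+\eta\text{ on }[0,\rho])&\leq C(\eta^2/\rho)^{3/4}.\label{Wedge2}
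\end{align}
These are the survival probabilities in planar wedges of angles $\pi/3$ and $2\pi/3$ \cite{De}.

We also need time reversal. If $f$ is a two-sided Brownian motion and $h=f\cL_t$, then $(f,h)$ and $(-h,-f)$ have the same law modulo a common additive constant. Indeed, for the stationary TASEP at density $1/2$, reversing time reverses the jumps, and changing the sign of the height restores them. The identity passes to the scaling limit \cite{MQR,NQR}. So we may sample the Brownian motion $h$ first and set
\begin{equation}\label{Reverse}
f(x)=\inf_y[h(y)-\check\cL_t(y,x)],
\end{equation}
with an independent copy $\check\cL_t$ of $\cL_t$.

\section{Exchange of a single slab}\label{sect4}

Fix $N$ and $\theta$, rescale with $R=n_0N$ in place of $r$, and put $L=L^\theta$. Let $M$ be either $G$ or some $L^{\theta'}$. We write $M_s$ for the kernel of a slab of thickness $s$. The factors of a product always belong to consecutive slabs and are independent. Time is cut only at the points of a grid with mesh of order $N^{-1/2}$, and we suppress the resulting rounding of thicknesses. To a thickness $s$ we associate
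\[
\ell=s^{2/3},\quad \vartheta=\Lambda^3\sqrt\ell,\quad \lambda=\Lambda^{10}\ell,\quad \delta_s=(Ns)^{-1/7},\quad W_s=\tfrac14(Ns)^{30\e}\log N.
\]
We call $M$ a \emph{model} if for $N^{-1/2}\leq s\leq1/2$ it has the following properties.
\begin{itemize}
\item[(M1)] W.o.p.\ $M_s(x,y)\leq\sqrt\ell\,[\Lambda(1+|x|/N)-\psi_{W_s}((y-x)/\ell)]$ for all $x,y$, and $M_s(x,y)\geq-\Lambda\sqrt\ell-(y-x)^2/s$ for $|x|\leq N$, $|y-x|\leq W_s\ell$.
\item[(M2)] For sets $I_i\subset[-N,N]$ at mutual distance at least $\Lambda^3\ell$, the restrictions of $M_s$ to $\{x\in I_i,\ |y-x|\leq\Lambda\ell\}$ are independent, up to a negligible error in total variation.
\item[(M3)] $\cW(fM_sg,fL_sg)\prec\sqrt\ell\,\delta_s$ if $f,g$ are supported in a common interval of length $\Lambda^{12}\ell$.
\end{itemize}
Note that (\ref{Z1}), (\ref{Z2}) with $Z_r\leq\Lambda$ force a geodesic with $|y-x|\leq\Lambda$ to have $\osc\pi\leq C\Lambda^2$. This is the source of (M2). By (\ref{ExpTail}) it applies to exponential weights, and (M2) follows for the landscape by weak convergence. The landscape satisfies (M1) by Section~\ref{sect3}.

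In (M1) the linear growth of $\psi$ dominates the term $|x|/N$, so only $|x|\leq N$ plays a role. A \emph{hybrid} is a product of boundedly many slabs of $M$ and $L$. Since $W_ss^{-1/3}$ decreases in $s$, convexity shows that hybrids satisfy (M1) with $C\Lambda$ in place of $\Lambda$.

Let $\Xi=[-2W,2W]$. We call $h$ \emph{regular} on an interval if there
\[
|h(x)-h(y)|\leq C\varpi(x-y),\qquad \varpi(z)=\Lambda(|z|+N^{-1/3})^{1/2}+W|z|.
\]

\begin{lemma}\label{Reg}
Let $K$ be a hybrid of thickness $t\leq1$. W.o.p.\ the following statements and their time reversals hold.
\begin{itemize}
\item[(a)] If $t\geq1/2$, then $K(x,\cdot)$ is regular on $\Xi$ for every $x\in\Xi$.
\item[(b)] If $f$ is supported in $\Xi$ and regular there, then $fK$ is regular on the $t^{2/3}$-neighborhood of $\Xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an almost optimal chain of intermediate points ending at $y$. Let $\upsilon(u)$ be its mean velocity during the last $u$ units of time. We claim that, for $u=t,t/2,t/4,\dots$,
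\begin{equation}\label{Velo}
|\upsilon(u)|\leq C(W+\Lambda^{2/3}u^{-1/3}).
\end{equation}
For $u=t$ this is clear in case (a). In case (b) it follows from (M1), by comparison with a start at the point of $\Xi$ nearest to $y$. Next apply the lower bound in (M1) to the last $u$ units of time and the upper bound to their two halves. This gives
\begin{equation}\label{Velo2}
|\upsilon(u/2)-\upsilon(u)|\leq C\Lambda^{1/2}u^{-1/3},
\end{equation}
as long as $|\upsilon(u)|\leq W_uu^{-1/3}/10$. Since (\ref{Velo}) implies this proviso, summation proves the claim.

If $|y-y'|\leq t^{2/3}$, choose $u^{2/3}$ of order $|y-y'|+N^{-1/3}$ and redirect the last $u$ units of time to $y'$. By (M1) the loss is at most $C\Lambda u^{1/3}+2|\upsilon(u)||y-y'|\leq C\varpi(y-y')$. If $|y-y'|>t^{2/3}$, case (a) follows directly from (M1). In case (b) we may then assume $y,y'\in\Xi$. We move the starting point by $y'-y$ as well, stopping at the boundary of $\Xi$. This loses at most $C\varpi(y-y')$.
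\end{proof}

Let $f,g$ be supported in $[-W,W]$. Replace $f$ on $\Xi$ by the regular function
\[
\max\Big\{f(x),\ \sup_z[f(z)-C\varpi(x-z)]\Big\},
\]
and do the same with $g$. By Lemma~\ref{Reg}(a), w.o.p.\ this does not change $fKg$ for any hybrid of thickness in $[1/2,1]$. We call the new pair \emph{prepared}. By (M1), the almost optimal chains of the original problem stay in $[-W-\Lambda,W+\Lambda]$. So for a prepared pair we may restrict intermediate profiles to $\Xi$, and all of them are regular.

Let $s\leq W^{-3}$. A regular function $B$ satisfies
\begin{equation}\label{Tame}
|B(x)-B(y)|\leq C\Lambda(|x-y|+\ell)^{1/2}+C|x-y|/\sqrt\ell.
\end{equation}
By the H\"older bounds of Section~\ref{sect3}, w.o.p.\ so does $B=L_tg$ on $[-4W,4W]$, for all $g$ supported there, provided $s\leq(t/W)^3$. From (\ref{Tame}) and (M1) we get w.o.p.
\begin{equation}\label{Local}
M_sB(x)=\sup_{|y-x|\leq\Lambda\ell}[M_s(x,y)+B(y)],\qquad |M_sB-B|\leq\Lambda^2\sqrt\ell.
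\end{equation}

Divide the line into \emph{cells} of length $\Lambda^7\ell$, rounded to a multiple of the lattice spacing. A cell is \emph{active} for $h+B$ if on it $h+B$ comes within $4\vartheta$ of its global supremum. A \emph{cluster} is a maximal run of active cells. It is \emph{short} if it has at most $2\Lambda^2$ cells. Let $I^+$ be the $\Lambda\ell$-neighborhood of a cluster $I$. By (\ref{Local}), w.o.p.
\[
hM_sB=\max_I\ h_IM_sB_{I^+},
\]
and by (M2) the terms of the maximum are independent. The same holds for $L_s$. Hence, with $n$ the number of active cells, (M3) gives
\begin{equation}\label{Clust}
\Delta(h,B):=\cW(hM_sB,hL_sB)\prec
\begin{cases}
n\sqrt\ell\,\delta_s&\text{if all clusters are short},\\
\sqrt\ell&\text{always}.
\end{cases}
\end{equation}

\begin{proposition}\label{Slab}
Let $N^{-1/2}\leq s\leq t^4W^{-6}$, $t\leq 1$.
\begin{itemize}
\item[(i)] Let $h,g$ be supported in $[-4W,4W]$ and $B=L_tg$. W.o.p.\ all clusters are short and $n\prec t^{-C}$. Hence w.o.p.\ $\Delta(h,B)\prec t^{-C}\sqrt\ell\,\delta_s$.
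\item[(ii)] Let $f,B$ be supported in $\Xi$ and regular there, let $h=fM_t$, and let $s\geq\delta$. Then $\E\Delta(h,B)\prec t^{-C}\sqrt\ell\,\delta_s$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By Proposition~\ref{Struct}(a) and scaling, $B$ is nearly Brownian on each interval of length $t^{8/3}(4W)^{-3}$, which is much larger than $\lambda$. Apply Lemma~\ref{Peaks} to the even cells and to the odd cells. It shows that such an interval contains at most $2\Lambda$ active cells. Now cover $[-4W,4W]$ by overlapping intervals of this length.

(ii) For $s\leq u\leq tW^{-3}$ write $h=h'M_u$ and condition on the regular function $h'$. Let $J$ have length at most $\Lambda^{-4}u^{2/3}$. By (\ref{Local}), to compute $h$ on $J$ we may restrict $h'$ to the $\Lambda u^{2/3}$-neighborhood of $J$. Let $\Pb_L$ refer to $h=h'L_u$ instead. Under $\Pb_L$ the function $h$ is nearly Brownian on $J$.

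For functions $g_i\leq g_0$ supported in $J$ put $X_i=\sup(h+g_i)$. For a set $S$ of bounded size,
\[
\big(2\eta-X_0+\min_{i\in S}X_i\big)_+=\min_{i\in S}\max\{X_0,X_i+2\eta\}-X_0.
\]
A minimum is an alternating sum of maxima, and each of these maxima has the form $h'M_ug$. So (M3) applies to the expectation of the right side and gives
\begin{equation}\label{Transfer}
\Pb\big(\min_SX_i\geq X_0-\eta\big)\leq2\,\Pb_L\big(\min_SX_i\geq X_0-2\eta\big)+O_\prec(u^{1/3}\delta_u/\eta).
\end{equation}
We use this with $\eta=4\vartheta$. The $X_i$ are the suprema of $h+B$ over alternate cells, and $X_0$ is their maximum.

First take $u=tW^{-3}$ and $|S|=1$, and sum over all cells. Lemma~\ref{Peaks} gives $\E n\prec t^{-C}+\delta/s\prec t^{-C}$. The same argument applies at thickness $\Lambda^{21}s$.

Next take $u=\Lambda^{21}s$, and fix a run of $2\Lambda^2$ cells. Average (\ref{Transfer}) over the subsets $S$ of size $j$ of its $\Lambda^2$ even cells. By Lemma~\ref{Peaks} the first term on the right averages to at most $2\Lambda^{-j}$, and we choose $j$ large. So, given $h'$, the whole run is active with probability $O_\prec(\delta_s)$. By (\ref{Local}), an active run must meet a cell of thickness $u$ which is active for $h'+B$. The expected number of runs that do so is $O_\prec(t^{-C})$, by the first step. Hence some cluster fails to be short with probability $O_\prec(t^{-C}\delta_s)$, and (\ref{Clust}) concludes the proof.
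\end{proof}

\section{Linear response}\label{sect5}

Proposition~\ref{Slab} bounds the effect of one slab by $s^{1/3}\delta_s$, and there are $1/s$ slabs. We now gain a factor $s$ under four linear constraints.

Let $0<b\leq1/4$, $N^{-1/2}\leq s\leq(b/W)^{100}$, and $N^{-1}\leq\eta\leq1$. An \emph{$\eta$-perturbation} is a random kernel $K$ whose law is invariant under lattice translations, and which satisfies (M1)--(M3) at thickness $s$ with $\eta$ in place of $\delta_s$.

\begin{proposition}\label{Linear}
To each $\eta$-perturbation $K$ one can assign a vector $\ba(K)\in\R^4$ such that the following holds. Let $K_0,\dots,K_4$ be $\eta$-perturbations, $|c_i|\leq1$, and $\sum c_i\ba(K_i)=0$. Then for all $f,g$ supported in $[-3W,3W]$, all $t,t'\in[b,1]$, and all 1-Lipschitz $\phi$,
\begin{equation}\label{LinEq}
\sum_ic_i\,\E\big[\phi(fL_tK_iL_{t'}g)-\phi(fL_tL_sL_{t'}g)\big]\prec b^{-C}\big(\eta s^{4/3}+\eta^{3/2}s^{1/3}\big).
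\end{equation}
If only the first two coordinates of $\sum c_i\ba(K_i)$ vanish, (\ref{LinEq}) holds with $s$ in place of $s^{4/3}$. The second coordinate of $\ba(K)$ vanishes if the law of $K$ is reflection invariant.
\end{proposition}

\begin{proof}
\textit{Step 1: a hard wall with a local defect.} Put $h=fL_t$ and $B=L_{t'}g$. We work on $[-4W,4W]$. W.o.p.\ $h+B$ is far below its supremum outside $[-3W-\Lambda,3W+\Lambda]$, so the ends of the interval play no role. Given $h$ and $B$, the difference in (\ref{LinEq}) for one kernel $K$ equals
\begin{equation}\label{Lin1}
-\int\phi'(m)\big[\Pb(hKB\leq m)-\Pb(hL_sB\leq m)\big]\dx m.
\end{equation}
By (\ref{Local}) only levels with $|m-\sup(h+B)|\leq\vartheta$ contribute. An $m$-cluster is a maximal run of cells on which $h+B$ reaches $m-\vartheta$. By Proposition~\ref{Slab}(i), w.o.p.\ the $m$-clusters at these levels are short and belong to a family of $O_\prec(b^{-C})$ runs. Both probabilities in (\ref{Lin1}) factorize over the $m$-clusters.

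For a run $I$ of at most $2\Lambda^2$ cells let
\[
T_I(m)=\Pb(h_IKB_{I^+}\leq m)-\Pb(h_IL_sB_{I^+}\leq m)
\]
if $I$ is an $m$-cluster and $\sup_I(h+B)\leq m+\vartheta$. Let $T_I(m)=0$ otherwise. By assumption $\int|T_I|\dx m\prec\eta\sqrt\ell$. The density bound of Proposition~\ref{Struct}(c) then gives $\sup|T_I|\prec\eta^{1/2}$. Expand the difference of the two products in the $T_I$. The terms of degree two and higher contribute $O_\prec(b^{-C}\eta^{3/2}\sqrt\ell)$ to (\ref{Lin1}).

In the linear term, $T_I$ is multiplied by the conditional probability that $h+\tilde B\leq m$ outside $I$, where $\tilde B=L_sB$. Put
\[
U=m-h-\tilde B,\qquad U^\perp=h-\tilde B.
\]
For each endpoint $z$ of a cell define
\[
V_z=\frac12\sum_{I:\ z\in\partial I}T_I(m)\,\Id\{U\geq0\text{ on }[z-\lambda,z+\lambda]\setminus I\}.
\]
The expectation of the linear term is
\begin{equation}\label{Lin2}
-\sum_z\int\phi'(m)\,\E\big[V_z\,\Id\{U\geq0\text{ outside }[z-\lambda,z+\lambda]\}\big]\dx m.
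\end{equation}
The $V_z$ are translates of one local observable $V=V_0$, and $\int|V|\dx m\prec\eta\sqrt\ell$.

\smallskip
\textit{Step 2: the moments.} Let $\mathbb M$ be the $\sigma$-finite measure under which $h,B$ are independent two-sided Brownian motions, $\tilde B=L_sB$, and $m$ has Lebesgue measure. Then $U$ and $U^\perp$ have independent Brownian increments of variance $4$. Put $u_\pm=U(\pm\lambda)$ and $u_\perp=U^\perp(\lambda)-U^\perp(-\lambda)$. Let $\mathfrak m$ be the image of $V\dx\mathbb M$ under $(u_-,u_+,u_\perp)$. This signed measure has mass $O_\prec(\eta\sqrt\ell)$. Up to a negligible part it is carried by $u_\pm,u_\perp\prec\sqrt\ell$. Consider its five moments
\begin{equation}\label{Moments}
\int u_-u_+\ \big(1,\ u_\perp,\ u_\perp^2,\ u_-^2+u_+^2,\ u_-^2-u_+^2\big)\,\dx\mathfrak m.
\end{equation}
We define $\ba(K)$ to be the first four. Reflection exchanges $u_\pm$ and changes the sign of $u_\perp$, which proves the last claim of the proposition.

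The fifth moment corresponds to a total derivative. With $a$ the cell length, let
\[
V^*=\Id\{U\geq0\text{ on }[-\lambda,\lambda]\}\big(\Id\{U(a)\leq\sqrt\ell\}-\Id\{U(-a)\leq\sqrt\ell\}\big).
\]
For $V^*$ the sum (\ref{Lin2}) telescopes to zero. A Brownian motion of variance $4$, started at $x$ and killed at $0$, has first moment $x$ and third moment $x^3+12rx$ at time $r$. Hence the first four moments of $V^*$ vanish, and the fifth equals $16a\ell^{3/2}$.

From now on $V$ denotes the combination of the observables of the $K_i$ with coefficients $c_i$. After adding a multiple $O_\prec(\eta)$ of $V^*$, all five moments vanish. The sum (\ref{Lin2}) has $O_\prec(1/\ell)$ terms, so it suffices to bound each by $O_\prec(b^{-C}\eta\ell^3)$. We translate so that $z=0$.

\smallskip
\textit{Step 3: Brownian input.} Let $\rho=(b/W)^4$ and $t_0=\rho^2$. Write $h=h'L_{t_0}$ and $B=L_{t_0}B'$. Let $\Gamma(m)$ be the expectation in (\ref{Lin2}) conditioned on $h',B'$. Let $\Gamma_0(m)$ be the same with the constraint $U\geq0$ imposed only for $\lambda\leq|x|\leq\rho$. We claim that w.o.p.\ $|\Gamma|\leq|\Gamma_0|$.

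If $m<\sup(h'+B')-\Lambda^3t_0^{1/3}$, then $\Gamma$ vanishes by (\ref{Local}). Otherwise use Proposition~\ref{Slab}(i) at thickness $t_0$. Each of $[-\rho,-\rho/2]$ and $[\rho/2,\rho]$ contains an inactive cell, and on these cells $U\geq0$ holds automatically. By (M2) the part between the two cells is independent of the part outside. So $\Gamma$ and $\Gamma_0$ equal a common factor times a probability, and the probability is smaller for $\Gamma$. This proves the claim.

By (\ref{Local}), $\int|\Gamma_0|\dx m$ depends only on the increments of $h',B'$ on $[-2\rho,2\rho]$. There they are nearly Brownian. At the cost of a factor $\Lambda^2$ we replace them by two-sided Brownian motions, and we again write $\mathbb M$ for the resulting measure. With $\Psi={\rm sgn}\,\Gamma_0$, a function of $h'-m$ and $B'$ on $[-2\rho,2\rho]$, it remains to bound
\begin{equation}\label{Lin3}
\int\Psi\,V\,\Id\{U\geq0\text{ for }\lambda\leq|x|\leq\rho\}\,\dx\mathbb M.
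\end{equation}

\smallskip
\textit{Step 4: time reversal.} By (\ref{Reverse}) we may sample $h$ and $\tilde B$ first. Then, with independent landscapes, we recover $h'$ from $h$, $B$ from $\tilde B$, and $B'$ from $B$. For $D\geq4\lambda$ let $\Psi_D$ be the value of $\Psi$ when the infima defining $h'$ and $B'$ are restricted to $|y|\geq2D$.

By (\ref{Local}), $V$ depends only on $h,\tilde B$ and $\check\cL_s$ within $[-\lambda,\lambda]$. In contrast $\Psi_D$ depends on them only outside $(-D,D)$. By (M2) the two parts of $\check\cL_s$ are independent.

Let $D\leq\rho_1=\rho^3$. Fix values of size $O_\prec(\sqrt D)$ for $U(\pm D)$ and $U^\perp(D)-U^\perp(-D)$. We claim that then
\begin{equation}\label{Shock}
\Pb\big(\Psi_D\neq\Psi_{2D},\ U\geq0\text{ for }D\leq|x|\leq\rho\big)\prec(D/\rho_1)^3.
\end{equation}
If $\Psi_D\neq\Psi_{2D}$, then for some $|x|\leq2\rho$ one of the two infima over $|y|\geq2D$ is attained at a point $|y_*|\leq4D$. Suppose it is the one defining $h'$. Apply Proposition~\ref{Struct}(b) to $\check\cL_{t_0}$ on $[-5\rho_1,5\rho_1]$, and let $j$ attain the maximum at $(y_*,x)$. Then $y_*$ also minimizes $h-\xi_j$ over $2D\leq|y|\leq5\rho_1$. Consequently the increments, counted from $4D$ to the right, satisfy
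\[
\xi_j\leq h+O_\prec(\sqrt D),\qquad h\leq-\tilde B+O_\prec(\sqrt D)
\]
up to $5\rho_1$. The same holds to the left of $-4D$. The three functions are independent and $\xi_j$ is nearly Brownian. So (\ref{Wedge1}) gives a factor $(D/\rho_1)^{3/2}$ on each side, and we sum over $j\leq k$. The infimum defining $B'$ is treated alike, because $B-\tilde B\prec\sqrt\ell$. This proves (\ref{Shock}).

The same argument shows that replacing $\Psi$ by $\Psi_{4\lambda}$ changes (\ref{Lin3}) by $O_\prec(\eta\sqrt\ell\,(\ell/\rho_1)^3)$.

\smallskip
\textit{Step 5: expansion.} Integrate $V\Id\{U\geq0\text{ for }\lambda\leq|x|\leq D\}$ over everything inside $(-D,D)$, keeping $U_\pm=U(\pm D)$ and $U_\perp=U^\perp(D)-U^\perp(-D)$ fixed. The result is the density
\[
\mathcal N_D=\int\mathsf q_{D-\lambda}(U_-,u_-)\,\mathsf q_{D-\lambda}(U_+,u_+)\,\mathsf p_{2D-2\lambda}(U_\perp-u_\perp)\,\dx\mathfrak m.
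\]
Here $\mathsf p$ is the heat kernel and $\mathsf q(U,u)=\mathsf p(U-u)-\mathsf p(U+u)$. The integrand is odd in $u_-$ and odd in $u_+$. So its Taylor polynomial of degree four contains only the monomials in (\ref{Moments}), and it integrates to zero. The fifth derivatives are $O(D^{-4})$, whence $\mathcal N_D\prec\eta\ell^3D^{-4}$. Only $U_\pm,U_\perp\prec\sqrt D$ contribute, so that
\begin{equation}\label{Taylor}
\|\mathcal N_D\|_{L^1}\prec\eta\ell^3D^{-5/2}.
\end{equation}

Write $\Psi_{4\lambda}=\sum_{D<D_*}(\Psi_D-\Psi_{2D})+\Psi_{D_*}$, where $D$ runs over $4\lambda,8\lambda,\dots$ and $D_*\in(\rho_1/2,\rho_1]$. The term with index $D$ does not depend on the inside of $(-D,D)$. By (\ref{Shock}) and (\ref{Taylor}), (\ref{Lin3}) is
\[
\prec\ \eta\ell^{7/2}\rho_1^{-3}+\sum_{D\leq D_*}\eta\ell^3D^{-5/2}(D/\rho_1)^3\ \prec\ b^{-C}\eta\ell^3.
\]
This proves (\ref{LinEq}). If only two moments vanish, we expand to degree three. Then (\ref{Taylor}) becomes $\eta\ell^{5/2}D^{-2}$, and (\ref{Lin2}) is $O_\prec(b^{-C}\eta\ell^{3/2})$.
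\end{proof}

As a first application, the law of the landscape is almost Lipschitz in its parameters. In the original units put
\[
|\theta|_N=R^{2/3}|v|+R^{1/3}|p|+|\sigma|+|\tau|,\qquad R=n_0N.
\]

\begin{lemma}\label{Lip}
If $|\theta'-\theta|_N\leq\eta$ and $N^{-1}\leq\eta\leq N^{-1/20}$, then $\dist_W(L_1^{\theta'},L_1^\theta)\prec\eta$.
\end{lemma}

\begin{proof}
For $v,p,\sigma$ use the same $\cL$ on both sides. For $\tau$ fix a large integer $j_0$, put $s=\eta^{1/j_0}$, and let
\[
d_j=\sup_{|\zeta|\leq s^j}\dist_W(\cL_{1+\zeta},\cL_1).
\]
We show that $d_j\prec s^{j-4}$ for $6\leq j\leq j_0$. Since $j_0$ is arbitrary, this suffices. For $j=6$ it is H\"older continuity in time.

Assume the bound for $j$ and let $|\zeta|\leq s^j$. By scaling, $K_0=\cL_{s(1+\zeta)}$ and $K_1=\cL_s+s^{1/3}s^{j-4}$ are reflection invariant $s^{j-4}$-perturbations. Choose $c_0,c_1$ with $\max|c_i|=1$ so that the first coordinate of $c_0\ba(K_0)+c_1\ba(K_1)$ vanishes. Proposition~\ref{Linear}, with $t=t'=(1-s)/2$, gives
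\[
c_0\,\E[\phi(f\cL_{1+s\zeta}g)-\phi(f\cL_1g)]+c_1\,\E[\phi(f\cL_1g+s^{j-11/3})-\phi(f\cL_1g)]\prec s^{j-3}.
\]
Test this on the mean of the kernel at $(0,0)$. The first bracket is then $O(s^{j+1})$, so $c_1\prec s^{2/3}$. Hence $|c_0|=1$, and the second term is $O_\prec(s^{j-3})$ for every test. So $d_{j+1}\prec s^{j-3}$.
\end{proof}

\section{The quadratic remainder}\label{sect6}

In the exchange, the slab to be replaced is preceded by $M$ and not by $L$. We now show that this makes little difference. We use four thicknesses $b\gg r\gg s_1\gg s$, defined by
\begin{equation}\label{Scales}
r=b^{C_1},\qquad s_1=r^{C_1},\qquad s=s_1^{C_1},\qquad \delta=s^{C_1},
\end{equation}
with $C_1$ a large absolute constant. They are fixed powers of $N$, independent of $\e$.

\begin{proposition}\label{Quad}
Let $M$ be a model, $(f,g)$ a prepared pair, and $\phi$ 1-Lipschitz. Let $t,t'\geq b$ and $t+r+t'\in[1/2,1]$. For $h$ supported in $\Xi$ put
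\[
\Phi(h)=\E[\phi(hM_rL_{t'}g)-\phi(hL_rL_{t'}g)].
\]
Then
\[
\E\Phi(fM_t)-\E\Phi(fL_t)\prec\delta\big(b^{-C}s_1^{1/6}+s_1^{-C}s^{1/42}+s^{-C}\delta^{1/2}\big).
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{Slab}(i),
\begin{equation}\label{PhiSmall}
\sup_h|\Phi(h)|\prec b^{-C}\delta.
\end{equation}
We interpolate through the profiles $fM_uL_{t-u}$. The step from $u=0$ to $s_1$ and the step from $u=t-s_1$ to $t$ are handled by Proposition~\ref{Slab}(i) and (ii), applied separately to the two terms of $\Phi$. Each costs $b^{-C}s_1^{1/3}\delta_{s_1}\leq b^{-C}s_1^{1/6}\delta$.

In between we move in steps of size $s$. In one step we compare $\E\Phi(hPL_{u'})$ for $P=M_sL_s$ and $P=L_sL_s$. Here $h=fM_u$, $u\geq s_1$, and $u'\geq s_1/2$. We condition on $h$ and $L_{u'}$, and put $B_y=L_{u'}(\cdot,y)$.

\smallskip
\textit{Reduction to finitely many variables.} Cover $[-3W/2,3W/2]$ by the middle halves of intervals $J$ of length $\rho=(s_1/W)^4$. On each $J$, Proposition~\ref{Struct}(b) gives $B_y=\max_j[q_j(y)+\xi_j]$ for all $y\in\Xi$. We include the $q_j,\xi_j$ in the conditioning.

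Call a cell in $[-3W/2,3W/2]$ active if it is active for some $h+B_y$. On such a cell one of the functions $h+\xi_j$ comes within $4\vartheta$ of its supremum over $J$. By Lemma~\ref{Peaks}, w.o.p.\ each $J$ contains at most $2k\Lambda$ active cells. So the clusters are short and their number is $O_\prec(s_1^{-C})$.

Assign to each cluster $I$ an interval $J$ whose middle half meets it. Call $j$ \emph{relevant} for $I$ if on $I^+$ the function $h+\xi_j$ comes within $4\vartheta$ of its supremum over $J$. Put
\[
h^*(y)=\max_I\ \max_{j\text{ relevant}}\big[q_j(y)+h_IP(\xi_j)_{I^+}\big].
\]
Clearly $h^*\leq hPL_{u'}$. Since $(f,g)$ is prepared, the whole problem has almost optimal chains inside $[-W-\Lambda,W+\Lambda]$. By (\ref{Local}) and the regularity of $h$, such a chain enters $P$ in a cluster and leaves it at a point where a relevant $j$ attains $B_y$. So in $\E\Phi$ we may replace $hPL_{u'}$ by $h^*$.

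Call $I$ \emph{good} if all its relevant $\xi_j$ differ by constants on $I^+$.

\smallskip
\textit{All clusters good.} Then $h^*$ is a function of one variable $X_I=h_IP(\xi_j)_{I^+}$ per cluster. By (M2) these variables are independent. By (M3) the two laws of $X_I/\sqrt\ell$ are at Wasserstein distance $O_\prec(\delta_s)$. Apply Proposition~\ref{Struct}(c) to the second factor of $P$. It shows that both laws have densities of variation $O_\prec(1)$. Convolving them with the uniform law on $[0,\delta_s^{1/2}]$, we see that their total variation distance is $O_\prec(\delta_s^{1/2})$. By (\ref{PhiSmall}) this case contributes $O_\prec(s^{-C}\delta^{3/2})$, also after summing over the steps.

\smallskip
\textit{Some cluster not good.} This event depends only on the conditioned variables. We treat the two terms of $\Phi$ separately and condition on everything except the exchanged slab. Proposition~\ref{Slab}(i) then bounds the contribution by $O_\prec(s_1^{-C}s^{1/3}\delta_s)$ times the probability of the event.

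On this event there are an endpoint $z$ of a cell, near the middle half of its $J$, and indices $i<j$ with the following properties. With all functions normalized to vanish at $z$,
\begin{equation}\label{Branch}
\xi_j-\xi_i\text{ is not constant on }[z-\lambda,z+\lambda],\qquad
\sup_J\big(h+\max\{\xi_i,\xi_j\}\big)\leq\Lambda^7\sqrt\ell.
\end{equation}
Given the $\xi$'s, apply (\ref{Transfer}) with $|S|=1$ to the last $s_1W^{-3}$ units of time of $h$. This replaces $h$ by a nearly Brownian function. The price is a doubled tolerance and an error $O_\prec(\delta/\sqrt\ell)$.

By (\ref{Record}), the first property in (\ref{Branch}) gives a point in $[z-\lambda,z+\lambda]$ at which $\xi_{ij}-\xi_i$ attains its running maximum and $\xi_{ij}$ touches $\xi_j$ from below. So, up to errors $O_\prec(\sqrt\ell)$,
\[
\xi_{ij}\leq\xi_i\leq-h\ \text{ left of }z,\qquad \max\{\xi_i,\xi_{ij}\}\leq-h\ \text{ right of }z,
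\]
throughout $J$. By (\ref{Wedge1}) and (\ref{Wedge2}) this has probability $O_\prec((\ell/\rho)^{9/4})$. There are $O_\prec(1/\ell)$ choices of $z,i,j$. So some cluster is not good with probability $O_\prec(s_1^{-C}s^{5/6}+\delta/s)$. Summed over the $1/s$ steps, this case contributes $s_1^{-C}s^{1/6}\delta_s+s^{-C}\delta^2$. Since $s^{1/6}\delta_s=s^{1/42}\delta$, the proof is complete.
\end{proof}

\section{Adjusting the parameters}\label{sect7}

\begin{proof}[Proof of Theorem~\ref{Crit}]
Put $\theta_N=\theta_0$ for $N\leq N_0$. For larger powers of two we construct $\theta_N$ inductively such that
\begin{equation}\label{Ind}
{\rm C}(N,\theta_N)\text{ holds},\qquad |\theta_N-\theta_{N/2}|_N\leq C_*N^{-1/7}.
\end{equation}
The constant $C_*$ depends only on $\sigma_0,\tau_0$. For $N_0$ large, $\sigma$ and $\tau$ then stay within a factor $2$ of $\sigma_0$ and $\tau_0$. Assume (\ref{Ind}) at all scales below $N$.

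\smallskip
\textit{$G$ is a model.} Let $|\theta-\theta_{N/2}|_N\prec\delta$. Summing (\ref{Ind}) gives $|\theta-\theta_{N'}|_{N'}\prec N'^{-1/7}$ for $N^{1/2}\leq N'<N$. Hence (M3) relative to $L^\theta$ follows from ${\rm C}(N',\theta_{N'})$, Lemma~\ref{Lip}, and scaling. Under the change of parameters, (\ref{Z1}) and (\ref{Z2}) persist if $\bar W$ and the coefficient of $\osc\pi$ are halved and $Z_r$ is increased by one. A union bound over the starting points gives (M1) and (M2). Thus $G$ is a model relative to $L^\theta$. So is every $L^{\theta'}$ with $|\theta'-\theta|_N\prec\delta$.

\smallskip
\textit{Choice of $\theta_N$.} Let $M$ be a model and $t\in[1/2,1]$. Exchange slabs of thickness $W^{-7}$ one at a time, with $M$ before and $L$ after the current slab. One of the two sides has duration at least $1/5$. So Proposition~\ref{Slab} applies to each exchange, and
\begin{equation}\label{Crude}
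\dist_W(M_t,L_t)\prec\delta.
\end{equation}
In the units associated with $\theta_{N/2}$, consider the four statistics
\[
S(K)=\big(\E K(0,-1),\ \E K(0,0),\ \E K(0,1),\ \E K(0,0)_+\big).
\]
Each has the form $\E\phi(fKg)$. Let $\chi$ have law $F_{\rm GUE}$, let $\alpha=\sigma\tau^{1/3}$, and let $\hat v,\hat p$ be the rescaled deviations of $v,p$ from their values in $\theta_{N/2}$. Then $S(L_1^\theta)$ is linearly equivalent to
\[
\big(\hat p,\ \beta,\ \hat v+\alpha\E\chi,\ \E(\hat v+\alpha\chi)_+\big).
\]
At $\hat v=0$ the Jacobian of the last two entries in $(\hat v,\alpha)$ is ${\rm Cov}(\chi,\Id\{\chi>0\})>0$. So $\theta\mapsto S(L_1^\theta)$ is a smooth diffeomorphism on a neighborhood of fixed size. By (\ref{Crude}) there is a $\theta_N$ with
\begin{equation}\label{Match}
S(L_1^{\theta_N})=S(G_1),\qquad |\theta_N-\theta_{N/2}|_N\prec\delta.
\end{equation}

\smallskip
\textit{Improvement.} Now take $L=L^{\theta_N}$. Let $M^0=G$. Let $M^1,\dots,M^4$ be the landscapes obtained by increasing one of the four rescaled parameters by $\delta$. For a prepared pair and $t\in[1/2,1]$ put
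\[
T^i_t=\E\phi(fM^i_tg)-\E\phi(fL_tg).
\]
With the scales (\ref{Scales}), the kernels $M^i_r$ are $\delta_r$-perturbations. Five vectors in $\R^4$ are linearly dependent, so there are $c_i$ with
\[
\sum_{i=0}^4c_i\,\ba(M^i_r)=0,\qquad \max|c_i|=1.
\]
The $c_i$ do not depend on $f,g,\phi,t$.

Cut $[0,t]$ into slabs of thickness $r$, except for a first and a last slab of thickness in $[b,2b]$. Write $T^i_t$ as the telescoping sum of the exchanges, with $M^i$ before and $L$ after the current slab. By Proposition~\ref{Slab} the first and last slabs contribute $O_\prec(b^{1/6}\delta)$. In every other term we replace the preceding $M^i$ by $L$, using Proposition~\ref{Quad}. We then form the combination with the $c_i$ and apply Proposition~\ref{Linear}. (The slabs of $G$ agree in law up to a translation by less than a lattice spacing, which can be absorbed in $f,g$.) Altogether
\begin{multline*}
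\delta^{-1}\sum_ic_iT_t^i\prec b^{1/6}+b^{-C}r^{1/6}+r^{-C}\delta^{1/2}\\
+r^{-1}\big(b^{-C}s_1^{1/6}+s_1^{-C}s^{1/42}+s^{-C}\delta^{1/2}\big).
\end{multline*}
For $C_1$ large, the right side is $O(b^{1/6})$.

Apply this at $t=1$ to the statistics $S$. By (\ref{Match}) the term $i=0$ vanishes. The other four terms are $\delta$ times the columns of an invertible Jacobian, up to $O(\delta^2)$. Therefore $c_1,\dots,c_4\prec b^{1/6}$, and so $|c_0|=1$. Using (\ref{Crude}) for $i\geq1$, we conclude that for all $t\in[1/2,1]$
\[
\dist_W(G_t,L_t)\prec b^{1/6}\delta.
\]
Since $b$ is a fixed negative power of $N$, we can now fix $\e$ small and $N_0$ large so that the first bound in (\ref{Cond}) holds. The second bound is proved in Appendix~\ref{AppB}.

At time $1/2$, both $L^{\theta_N}$ and $L^{\theta_{N/2}}$ are within $2\delta$ of $G$. Applying the statistics $S$ at that time improves (\ref{Match}) to $|\theta_N-\theta_{N/2}|_N\leq C_*\delta$. This completes the induction.

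\smallskip
\textit{Conclusion.} The limit $\theta=\lim\theta_N$ exists, and $|\theta-\theta_N|_N\leq C\delta$. By Lemma~\ref{Lip}, with this $\theta$ we have $\dist_W(\hat G_n,\hat L_n)\leq N^{-1/8}$ for $n\in[n_0N/2,n_0N]$. This is (\ref{MainEq}).
\end{proof}

\section{Limit shape, landscape, and stationary state}\label{sect8}

\begin{proof}[Proof of Corollary~\ref{Cor}]
By (\ref{MainEq}), $\E G_{0,n}(0,0)=vn+O(n^{1/3})$, so $v=\gamma(\nu)$. For small $h$ let $n=\lfloor|h|^{-1/(1/3-\kappa)}\rfloor$. Compute $\E G_{0,n}(0,hn)$ from (\ref{MainEq}) in the directions $\nu$ and $\nu+h$. This gives
\[
\gamma(\nu+h)=v+ph-\beta h^2+O(|h|^{2+\kappa}),
\]
uniformly in $\nu$. A uniform expansion of this kind implies that $\gamma$ is $C^2$ with the stated derivatives.

Consider a subsequential limit of the rescaled passage times on a countable dense set of points. It has independent increments and satisfies the reverse triangle inequality. By (\ref{MainEq}), its action on any finitely supported $f$ has the law of the KPZ fixed point started from $f$. The resulting operators are monotone and commute with the addition of constants. By \cite[Theorem 1.3]{DZ}, every family of operators with these four properties (independent increments, fixed point marginals, monotonicity, shift commutativity) is given by a directed landscape. Finally, $\cL(0,0;0,1)$ has law $F_{\rm GUE}$.
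\end{proof}

\begin{proof}[Proof of Theorem~\ref{StatThm}]
We work with $\bar G$ in the original units and may assume $\kappa\leq1/250$. Put
\[
T_0=\lfloor n^{11/10}\rfloor,\quad x_\pm=\pm T_0^{2/3+\kappa},\quad y_\pm=\pm n^{2/3+\kappa},\quad y_n=w(\tau n)^{2/3}.
\]
For $f$ supported in $[x_-,x_+]$ let $h=f\bar G_{-T_0,0}$ and
\[
Y[f]=\sup_{y_-\leq y\leq y_+}[h(y)+\bar G_{0,n}(y,y_n)]-h(0).
\]

\textit{Localization.} Property (M1) holds at every scale with the limiting $\theta$. Apply (\ref{Velo2}), at each scale with its own $\Lambda$, to the geodesics from $(0,-T)$ to $(y_n,n)$ and to $(0,0)$. It shows that their mean velocities during the last $u\geq n$ units of time are $O(u^{-1/3+\e})$. The probability of a failure at scale $u$ decays faster than any power of $u$. Hence w.o.p., uniformly in $T\geq2T_0$,
\[
\sigma(\tau n)^{1/3}Y_{n,T}(w)=Y[f_T],
\]
where $f_T$ is $\bar G_{-T,-T_0}(0,\cdot)$ restricted to $[x_-,x_+]$. If $u$ is the largest scale of failure, the left side is bounded by passage times in a box of size $Cu$. So the exceptional event contributes negligibly to all moments. By Lemma~\ref{Reg}(a) at scale $T_0$ and (M1) at scale $n$, we also have $|Y[f_T]|\leq n^{1/3+\kappa}$ w.o.p.

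\smallskip
\textit{Loss of memory.} Let $G^\pm=\bar G_{-T_0,0}(x_\pm,\cdot)$. By path crossing, $h-G^-$ and $G^+-h$ are non-decreasing on $[y_-,y_+]$. So for any two $f,f'$,
\[
|Y[f]-Y[f']|\leq(G^+-G^-)(y_+)-(G^+-G^-)(y_-).
\]
By (\ref{MainEq}) the right side has mean $8\beta x_+y_+/T_0+O(T_0^{5/24})=O(n^{0.31})$. At this cost we replace $f_T$ by an independent Brownian motion of variance $2\sigma^2$ on $[x_-,x_+]$.

\smallskip
\textit{Exchange.} Consider $\E(Y[f]-c)_+$ for $c\in\R$. Conditioning on $h$ and using (\ref{MainEq}), we replace $\bar G_{0,n}$ by the landscape. Next write $Y[f]=X_1-X_2$ with $X_2=h(0)$. Then
\[
(Y[f]-c)_+=\max\{X_1,X_2+c\}-X_2-c.
\]
Both random terms have the form $f\bar G_{-T_0,0}\,g$. So (\ref{MainEq}) lets us replace $\bar G_{-T_0,0}$ as well, with error $O(T_0^{5/24})$.

For the landscape the restrictions to $[x_-,x_+]$ and $[y_-,y_+]$ can be removed w.o.p., and Brownian motion is invariant. We obtain, uniformly in $c$ and $T\geq2T_0$,
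\begin{equation}\label{Calls}
\E(Y_{n,T}(w)-c)_+=\E(Y_w-c)_+ +O(n^{-1/50}),
\end{equation}
where $Y_w=\sup_x[B(x)+\cL(x,0;w,1)]$ and $B$ is a two-sided Brownian motion. The law of $Y_w$ is $F_w$ \cite{FS,CFS}, which is continuous and has exponential tails. Convergence in law follows from (\ref{Calls}), and $c\to-\infty$ gives the same error for the means. For the second moment use
\[
\E Y^2=2\int_0^\infty\big[\E(Y-c)_+ +\E(-c-Y)_+\big]\dx c.
\]
The range $c>Cn^\kappa$ is negligible, and the rest has error $O(n^{\kappa-1/50})$.
\end{proof}

\appendix

\section{Brownian comparison: proof of Proposition~\ref{Struct}}\label{AppA}

For functions $f_1,f_2,\dots$ let $f[(x,j)\to(y,i)]$, $j\geq i$, be the semi-discrete last passage value. It is the largest sum of increments along a path which moves from line $j$ to line $i$. Let $\cA_1>\cA_2>\dots$ be the parabolic Airy line ensemble. We translate so that $x,y\in[2,2A+2]$. By \cite{DOV} and \cite[Section 3]{SV}, $\cL_1$ can be coupled to $\cA$ so that for rational $x$
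\begin{equation}\label{SVrep}
\cL_1(x,y)=\max_j\big(Q_j(x)+\cA[(0,j)\to(y,1)]\big),
\end{equation}
where the $Q_j(x)$ are determined by $\cA$ on $(-\infty,0]$. It suffices to treat rational $x$, and $f$ with finite rational support, since all the claims are stable under uniform limits.

Put $\rho=A^{-3}$ and choose $y_1$ with $J\subset[y_1+2\rho,y_1+3\rho]$.

\subsection{Free lines}
By \cite[Theorem 1.8]{Da}, the law of $\cA$ is at most $C_k$ times the law of an ensemble whose top $k$ lines on a given unit interval are independent Brownian bridges, conditionally on everything else. On $[y_1,y_1+1]$ the slopes of the bridges are w.o.p.\ $O(A)$. Over the length $2A^{-5/2}$ their density relative to Brownian motion is then w.o.p.\ at most $2$.

So, at the cost of a factor $C_k$, we may assume the following. The increments of $\cA_1,\dots,\cA_k$ on $[y_1,y_1+2A^{-5/2}]$ are independent Brownian motions, independent of everything to the left of $y_1$.

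\subsection{Bounded depth}\label{Depth}
We show that, for $k$ large, w.o.p.\ every optimal path in (\ref{SVrep}) which ends in $[y_1,y_2]$, $y_2=y_1+3\rho$, is on one of the top $k$ lines at $y_1$.

Otherwise such a path visits line $k$ within $[y_1,y_2]$. We redirect it from there. Since w.o.p.\ the lines oscillate by at most $\sqrt\rho\log N$ on $[y_1,y_2]$, we get for all $u>0$
\[
\cL_1(x,y_2+u)-\cL_1(x,y)\geq\cA[(y_2,k)\to(y_2+u,1)]-C_k\sqrt\rho\log N.
\]
By path crossing the left side increases with $x$, so we may take $x=3A$. The function $\cL_1(3A,\cdot)$ has the law of a translate of $\cA_1$. In particular we may replace $y$ by $y_2$.

Let $u_i=4^i\rho\log^4N$, $1\leq i\leq n$, with $n$ maximal such that $u_n\leq A^{-5/2}$. Then $n\geq c\e\log N$. Divide the inequality at $u=u_i$ by $\sqrt{u_i}$ and sum over $i$. This gives $\Sigma\geq\Sigma_k-n$, where $\Sigma$ comes from the left side and $\Sigma_k$ from the last passage values.

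For Brownian lines, $\Sigma$ is a centered Gaussian with variance at most $Cn$. The variable $\Sigma_k$ is a supremum of such Gaussians. Its mean is $\mu_kn$, where $\mu_k\to\infty$ is the mean Brownian last passage value across $k$ lines in unit time. By Gaussian concentration, applied to $\Sigma$ and $\Sigma_k$ separately, the event has probability at most $C_ke^{-c\mu_k^2n}$. This is negligible for large $k$.

\subsection{Parts (a) and (b)}
Set $\xi_j(y)=\cA[(y_1,j)\to(y,1)]$. By Section~\ref{Depth} the representation in (b) holds, with $q_j$ determined to the left of $y_1$. Likewise $f\cL_1=\max_{j\leq k}(c_j+\xi_j)$, with the $c_j$ determined there. Rescale $[y_1,y_2]$ to $[0,3]$ and let the lines be Brownian motions $B_1,\dots,B_k$.

\smallskip
\textit{Claim.} Uniformly in $c_j\in[-\infty,\infty)$, not all infinite, the increments of $\max_j(c_j+B[(0,j)\to(\cdot,1)])$ on $[1,2]$ have a law bounded by $(\log N)^{C_k}$ times Wiener measure, up to a negligible part.

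\smallskip
This function is the top curve of $k$ Brownian motions, each reflected off the one below. We may assume $c_1\geq\dots\geq c_k$. We may also raise every $c_j$ to at least $c_1-\log^2N$, which w.o.p.\ does not affect the top curve. The transition density of the system is a determinant of derivatives and iterated integrals of the Gaussian density \cite{Wa}. So at time $1$ the gaps are w.o.p.\ at most $2\log^2N$, and they have a joint density bounded by $(\log N)^{C_k}$.

Now give the lowest curve the drift $\log^{-2}N$. Then independent exponential gaps with mean $2\log^2N$ are stationary, and in that state the top curve is a Brownian motion with the same drift \cite{OY1}. The stationary density is at least $(\log N)^{-C_k}$ on the range of our gaps, and the drifts cost bounded factors w.o.p. This proves the claim. Applied from time $1$, it gives (a) and shows that each $\xi_j$ is nearly Brownian.

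Let $i<j$. Replace $B_1,\dots,B_i$ by their melon $\beta_1\geq\dots\geq\beta_i$. This preserves all last passage values from line $i$ to line $1$ \cite[Proposition 4.1]{DOV}, and $\xi_i=\beta_1$. Let $\xi_{ij}(y)$ be the last passage value from $(0,j)$ to $(y,2)$ in the new lines. Then (\ref{Record}) holds.

The melon is a Dyson Brownian motion \cite{OY2}. Given the past, its density on $[1,3]$ relative to free motions is at most $\mathcal V(\beta(3))/\mathcal V(\beta(1))$, where $\mathcal V$ is the Vandermonde determinant. The numerator is w.o.p.\ at most $(\log N)^{C_k}$, and $\E\,\mathcal V(\beta(1))^{-1}<\infty$. So, at a polylogarithmic cost, all lines on $[1,3]$ are free and independent of the past. The increments of $\xi_i$ are then independent of $\xi_{ij}$, and the claim applies to $\xi_{ij}$. This proves (b).

\subsection{Part (c)}
Let $\chi(y)=\min\{y,6A-y\}$ on $[0,6A]$. Write each of the top $k$ lines as an affine function, plus $\zeta_i\chi$, plus a function vanishing at $0,3A,6A$. Let $\zeta$ be the average of the $\zeta_i$, and condition on everything else, including the differences $\zeta_i-\zeta$.

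By the Brownian Gibbs property \cite{CH}, $\zeta$ is a centered Gaussian with variance of order $(kA)^{-1}$, conditioned to exceed a threshold. The threshold is below $\zeta$, hence w.o.p.\ at most $CA$. So the conditional density of $\zeta$ is unimodal and bounded by $C_kA^2$.

By (\ref{SVrep}), $X(\zeta)=f\cL_1g$ is a supremum of affine functions of $\zeta$. The slope of each is the time which the path spends on the top $k$ lines. Thus $X$ is convex and non-decreasing. Section~\ref{Depth}, applied to all $y_1\in\rho\Z\cap[1,3A]$, shows that w.o.p.\ $X'(\zeta)\geq\rho$. On the half-line where this holds, $1/X'$ is monotone and at most $A^3$. The density of $X$ is the density of $\zeta$ times $1/X'$, so its variation is at most $C_kA^5$. \qed

\section{Propagation of the tail bound}\label{AppB}

We prove that $\|Z_r\|\leq\sqrt\Lambda$ in the induction step of Section~\ref{sect7}, with parameter $\theta_N$ and $r\in[R/2,R]$. Cut $[0,r]$ into $m=\lceil\log^9N\rceil$ slabs of almost equal thickness. Let $W',\bar W'$ be the windows of their scale, so that $m^{1/3}W'\gg\bar W$. Let $K_i$ be the kernel of slab $i$ in its own units.

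For $l\in\Z$ let $Z^{i,l}$ be the variable defined by (\ref{Z1}), (\ref{Z2}) for slab $i$ and $|x-l|\leq1/2$, with $\bar W'/2$ as window and $\frac12\osc\pi$ in place of $\osc\pi$. By the induction hypothesis $\|Z^{i,l}\|\leq C\sqrt\Lambda$. Let $Y^{i,l}\geq0$ be the smallest number such that, for $|x-l|\leq1/2$,
\begin{align*}
K_i(x,y)&\leq Y^{i,l}-\beta\psi_{W'/4}(y-x)&&\text{for all }y,\\
K_i(x,y)&\geq-Y^{i,l}-\beta(y-x)^2&&\text{for }x,y\in\Z/W',\ |y-x|\leq W'/4.
\end{align*}
Then $Y^{i,l}\leq Z^{i,l}$, and
\begin{equation}\label{Ygood}
\Pb(Y^{i,l}>\log^2N)\leq N^{-1/10}.
\end{equation}
Indeed, for $|y-x|\geq W'/2$ we have $\psi_{\bar W'/2}-\psi_{W'/4}\geq W'^2/16\gg\Lambda$, so these pairs are controlled by $Z^{i,l}$. The remaining pairs are covered by $O(W^3)$ squares of side $1/W'$, on each of which the parabola varies by $O(1)$. The supremum over a square and the value at a point have the form $fK_ig$. They are therefore within Wasserstein distance $O_\prec(\delta)$ of their counterparts for the landscape, which have exponential tails. This gives (\ref{Ygood}).

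Put $Y^i=\sup_l(Y^{i,l}-|l|/W^2)$, and define $Z^i$ in the same way. Union bounds give
\begin{equation}\label{Ynorm}
\E Y^i\leq C\log^2N,\qquad \big\|\max_iZ^i\big\|\leq C\sqrt\Lambda\log N.
\end{equation}
We claim that
\begin{equation}\label{Zsum}
Z_r\leq\Theta:=Cm^{-1/3}\Big(m+\sum_iY^i+\max_iZ^i\Big).
\end{equation}

Take a path $\pi$ from $|x|\leq1$ to $y$. Let $\zeta\geq|y-x|$ be the sum of its absolute displacements over the slabs, in the units of $r$. The terms $|l|/W^2$ add up to at most $(1+\zeta)/\bar W$. Summing the upper bounds and using Jensen's inequality,
\[
H(\pi)\leq Cm^{-1/3}\sum_iY^i-\beta\psi_{2\bar W}(\zeta)+(1+\zeta)/\bar W\leq\Theta-\beta\psi_{\bar W}(y-x).
\]
For the oscillation, use $Z^i$ in the slab where $\pi$ is farthest from $x$, and use $\beta\psi_{W'/4}(z)\geq|z|-C$ in the other slabs. Let $\zeta'\geq\osc\pi$ be obtained from $\zeta$ by replacing the displacement in that one slab by the oscillation there. Then
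\[
H(\pi)\leq\Theta/2-cm^{1/3}\zeta'+1+\zeta'\leq\Theta-\osc\pi.
\]
For (\ref{Z2}), follow the straight line from $x$ to $y$ and round the intermediate points to the mesh. The rounding costs $O(1)$ per slab. Use $Y^i$ in the interior slabs and $Z^i$ in the first and last. This proves (\ref{Zsum}).

For independent variables, Talagrand's inequality \cite[Theorem 6.21]{LT} states that $\|\sum Y^i\|\leq C(\E|\sum Y^i|+\|\max|Y^i|\,\|)$. With (\ref{Ynorm}) and $Y^i\leq Z^i$ we conclude
\[
\|Z_r\|\leq Cm^{2/3}\log^2N+Cm^{-1/3}\sqrt\Lambda\log N\leq\sqrt\Lambda.\qquad\qed
\]

\begin{thebibliography}{99}

\bibitem{ACH} A.~Aggarwal, I.~Corwin, and M.~Hegde, \emph{Scaling limit of the colored ASEP and stochastic six-vertex models}, arXiv:2403.01341.

\bibitem{AKQ} T.~Alberts, K.~Khanin, and J.~Quastel, \emph{The intermediate disorder regime for directed polymers in dimension $1+1$}, Ann. Probab. \textbf{42} (2014), 1212--1256.

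\bibitem{AL} M.~Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987), 803--847.

\bibitem{BFP} J.~Baik, P.L. Ferrari, and S.~P\'ech\'e, \emph{Convergence of the two-point function of the stationary TASEP}, arXiv:1209.0116.

\bibitem{BR} J.~Baik and E.M. Rains, \emph{Limiting distributions for a polynuclear growth model with external sources}, J. Stat. Phys. \textbf{100} (2000), 523--542.

\bibitem{BS} J.~Baik and T.M. Suidan, \emph{A GUE central limit theorem and universality of directed first and last passage site percolation}, Int. Math. Res. Not. (2005), 325--337.

\bibitem{BGZ} R.~Basu, S.~Ganguly, and L.~Zhang, \emph{Temporal correlation in last passage percolation with flat initial condition via Brownian comparison}, Comm. Math. Phys. \textbf{383} (2021), 1805--1888.

\bibitem{BM} T.~Bodineau and J.~Martin, \emph{A universality property for last-passage percolation paths close to the axis}, Electron. Comm. Probab. \textbf{10} (2005), 105--112.

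\bibitem{CFS} S.~Chhita, P.L. Ferrari, and H.~Spohn, \emph{Limit distributions for KPZ growth models with spatially homogeneous random initial conditions}, Ann. Appl. Probab. \textbf{28} (2018), 1573--1603.

\bibitem{CH} I.~Corwin and A.~Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014), 441--508.

\bibitem{Da} D.~Dauvergne, \emph{Wiener densities for the Airy line ensemble}, arXiv:2302.00097.

\bibitem{DOV} D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022), 201--285.

\bibitem{DV} D.~Dauvergne and B.~Vir\'ag, \emph{The scaling limit of the longest increasing subsequence}, arXiv:2104.08210.

\bibitem{DZ} D.~Dauvergne and L.~Zhang, \emph{Characterization of the directed landscape from the KPZ fixed point}, arXiv:2412.13032.

\bibitem{De} R.D. DeBlassie, \emph{Exit times from cones in $\R^n$ of Brownian motion}, Probab. Theory Related Fields \textbf{74} (1987), 1--29.

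\bibitem{FS} P.L. Ferrari and H.~Spohn, \emph{Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process}, Comm. Math. Phys. \textbf{265} (2006), 1--44.

\bibitem{GH} S.~Ganguly and M.~Hegde, \emph{Optimal tail exponents in general last passage percolation via bootstrapping and geodesic geometry}, Probab. Theory Related Fields \textbf{186} (2023), 221--284.

\bibitem{GRS} N.~Georgiou, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen, \emph{Stationary cocycles and Busemann functions for the corner growth model}, Probab. Theory Related Fields \textbf{169} (2017), 177--222.

\bibitem{Jo} K.~Johansson, \emph{Shape fluctuations and random matrices}, Comm. Math. Phys. \textbf{209} (2000), 437--476.

\bibitem{LT} M.~Ledoux and M.~Talagrand, \emph{Probability in Banach spaces}, Springer Verlag, Berlin, 1991.

\bibitem{MQR} K.~Matetski, J.~Quastel, and D.~Remenik, \emph{The KPZ fixed point}, Acta Math. \textbf{227} (2021), 115--203.

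\bibitem{NQR} M.~Nica, J.~Quastel, and D.~Remenik, \emph{One-sided reflected Brownian motions and the KPZ fixed point}, Forum Math. Sigma \textbf{8} (2020), e63.

\bibitem{OY1} N.~O'Connell and M.~Yor, \emph{Brownian analogues of Burke's theorem}, Stochastic Process. Appl. \textbf{96} (2001), 285--304.

\bibitem{OY2} N.~O'Connell and M.~Yor, \emph{A representation for non-colliding random walks}, Electron. Comm. Probab. \textbf{7} (2002), 1--12.

\bibitem{QS} J.~Quastel and S.~Sarkar, \emph{Convergence of exclusion processes and the KPZ equation to the KPZ fixed point}, J. Amer. Math. Soc. \textbf{36} (2023), 251--289.

\bibitem{SV} S.~Sarkar and B.~Vir\'ag, \emph{Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition}, Ann. Probab. \textbf{49} (2021), 1718--1737.

\bibitem{Wa} J.~Warren, \emph{Dyson's Brownian motions, intertwining and interlacing}, Electron. J. Probab. \textbf{12} (2007), 573--590.

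\end{thebibliography}
\end{document}
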